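\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
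\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Image}{Image}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Frobenius trace ideals need not stabilize]{Failure of Hartshorne--Speiser--Lyubeznik--Gabber stabilization along curves of non-$\bQ$-Gorenstein points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13A35, 14G17, 14H40}
\keywords{Non-$F$-pure ideals, trace ideals, $\bQ$-Gorenstein, Raynaud's theta divisor}

\begin{abstract}
In every characteristic $p>0$ we construct a normal, Cohen--Macaulay, $F$-injective threefold on which the images of the evaluation maps $\Hom(F^e_*R,R)\to R$ decrease forever. Consequently the limit of these ideals commutes neither with localization nor with completion, and the trace ideals of finite covers need not have a least element. We also prove stabilization on every $F$-finite Noetherian scheme whose non-closed points are each either $F$-pure, or normal with finitely generated anticanonical algebra.
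\end{abstract}

\maketitle

\section{Introduction}

An $F$-finite scheme $X$ of characteristic $p>0$ carries a descending chain of \emph{Frobenius trace ideals}
\[
J_e:=\Image\Big(\mathcal{H}om_{\cO_X}(F^e_*\cO_X,\cO_X)\xrightarrow{\ \phi\mapsto\phi(1)\ }\cO_X\Big).
\]
For $e\ge1$, each of them cuts out the locus where Frobenius does not split. When $X$ is Gorenstein, the chain is eventually constant by the theorem of Hartshorne--Speiser, Lyubeznik and Gabber \cite{HS,Lyu,Gab}, one of the basic finiteness theorems on $F$-singularities.

How much of this finiteness survives when $K_X$ is not $\bQ$-Cartier? Blickle, building on work with B\"ockle, proved in complete generality that a related chain stabilizes \cite{BB,Bli}. For the ideals $J_e$ themselves, stabilization was shown by Chiecchio, Enescu, Miller and Schwede when the anticanonical algebra $\bigoplus_{m\ge0}\cO_X(-mK_X)$ is finitely generated \cite{CEMS}. Graf and Schwede extended this to normal varieties on which finite generation fails at only finitely many points \cite[Theorem~C]{GS}, and they proved discreteness of jumping numbers under the same hypothesis. It has since turned out that in general $F$-jumping numbers can be irrational \cite{Aji} and jumping numbers of multiplier ideals can accumulate \cite{HU}. To our knowledge the stabilization problem has remained open. We answer it in the negative.

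\begin{thmA}[Failure of stabilization, Theorem~\ref{thm.fail}]
For every prime $p$ there is a normal, Cohen--Macaulay, $F$-injective quasi-projective threefold $X$ over $\overline{\bF}_p$, smooth outside an elliptic curve $T$, such that $J_e\ne J_{e+1}$ for all $e\ge0$. The chain of stalks fails to stabilize at infinitely many closed points of $T$. In particular, $(J_e)$ stabilizes on no open set meeting $T$.
\end{thmA}

By \cite{GS}, neither $\dim X$ nor $\dim T$ can be lowered. On the positive side, we extend the theorem of Graf and Schwede from varieties to all $F$-finite schemes, and we weaken its hypothesis.

\begin{thmB}[Stabilization, Theorem~\ref{thm.stab}]
Every $F$-finite Noetherian scheme $X$ carries a canonical coherent ideal $\rho_X\subseteq\bigcap_eJ_e$ which cuts out the non-$F$-pure locus. Assume that the local ring of each non-closed point is either $F$-pure, or normal with finitely generated anticanonical algebra. Then for $e\gg0$ the sheaf $J_e/\rho_X$ has finite length and $J_e=J_{e+1}$.
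\end{thmB}

For a ring $R$, put $J_\infty(R)=\bigcap_eJ_e(R)$. If $R$ is local, this is the annihilator of the Frobenius closure of zero in the injective hull of the residue field. It is thus the analogue, for Frobenius closure, of the big test ideal. On $F$-finite rings the big test ideal commutes with localization and completion, but $J_\infty$ does not.

\begin{thmC}[Localization and completion, Theorem~\ref{thm.loc}]
For every $p$ there are normal Cohen--Macaulay local domains $R$ and $Q$, essentially of finite type over $\overline{\bF}_p$ and of dimensions $3$ and $6$, and an element $u\in R$, such that
\[
J_\infty(R)\cdot R[1/u]\ne J_\infty(R[1/u])\qquad\text{and}\qquad J_\infty(Q)\cdot\widehat Q\ne J_\infty(\widehat Q).
\]
\end{thmC}

One can also replace Frobenius by arbitrary finite covers. For a module-finite extension of domains $R\subseteq S$, let $\tr(S)$ be the image of evaluation $\Hom_R(S,R)\to R$ at $1$. The intersection $\tau_+(R)$ of these ideals is the test ideal of plus closure \cite{DT}. For $F$-finite $R$, it is attained by a single cover if $R$ is normal and $\bQ$-Gorenstein \cite{BST}, and also if $R$ is $F$-pure \cite{DT}.

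\begin{thmD}[Finite covers, Theorem~\ref{thm.plus}]
For the three-dimensional ring $R$ of Theorem~C, no finite cover $S$ satisfies $\tr(S)=\tau_+(R)$. Moreover, $\tau_+(R)$ does not commute with localization.
\end{thmD}

The threefold $X$ is a family of cones over a fixed curve $C$ of genus two, polarized by $\omega_C\otimes M_t$, where $M_t$ moves along a curve in the Jacobian. The degree one part of $J_e$ vanishes at $t$ to an order which counts how many of $M_t,M_t^p,\dots,M_t^{p^{e-1}}$ lie on Raynaud's theta divisor. We arrange that infinitely many of these orbits return to the divisor forever.

A degree zero line bundle moving along a singular curve also drives the characteristic zero example of Hacon and Urbinati \cite[\S2]{HU}. Families of two-dimensional cones were used by Brenner and Monsky to show that tight closure does not localize \cite{BM}. The proof of Theorem~B combines Blickle's theorem with the anticanonical covers of \cite{CEMS}, and it uses no global generation.

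\begin{remark}
We do not know whether stabilization can fail on an $F$-rational variety. By \cite[\S1]{GS}, such an example would have dimension at least four. We also do not decide whether $\tau_+$ commutes with completion, as is expected in \cite{DT}.
\end{remark}

\section{Preliminaries}

\begin{convention}
All rings and schemes are Noetherian and $F$-finite of characteristic $p>0$. We write $F$ for the absolute Frobenius, $q=p^e$, and $k=\overline{\bF}_p$.
\end{convention}

\subsection{Trace ideals}

For a finite $R$-module $N$, let $\tr(N)$ be the sum of the images of all maps $N\to R$. Its formation commutes with flat base change. We say that $N$ \emph{generates} $N'$ if $N'$ is a quotient of a finite direct sum of copies of $N$. In that case $\tr(N')\subseteq\tr(N)$.

For a finite $R$-algebra $S$, the ideal $\tr(S)$ is the image of evaluation at $1$. Hence $J_e(R)=\tr(F^e_*R)$, and each $J_e$ commutes with localization, completion and \'etale base change. If $R$ is local and $E$ is the injective hull of its residue field, then applying $\Hom_R(-,E)$ to $\Hom_R(S,R)\to R\to R/\tr(S)\to0$ gives
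\begin{equation}\label{eq.matlis}
\ker(E\to E\otimes_RS)=\big(0:_E\tr(S)\big).
\end{equation}

We need the following result of Gabber \cite{Gab} and Blickle \cite{Bli}, and we recall their argument.

\begin{lemma}\label{lem.gabber}
Let $N$ be a finite $R$-module and let $\psi_1,\dots,\psi_r\colon F_*N\to N$ be $R$-linear. The descending chain defined by $N_0=N$ and $N_{i+1}=\sum_j\psi_j(F_*N_i)$ stabilizes.
\end{lemma}

\begin{proof}
The construction commutes with localization, so the supports of $N_i/N_{i+1}$ descend. After reindexing, they are all equal. If they are nonempty, localize at a generic point, so that $\fm^nN\subseteq N_1$ for some $n$. For $x\in\fm^n$ we have
\[
x^2N\subseteq xN_1=\sum\nolimits_j\psi_j(F_*x^pN)\subseteq\sum\nolimits_j\psi_j(F_*x^2N).
\]
Thus $x^2N\subseteq N_i$ for all $i$. Hence $N/\bigcap_iN_i$ has finite length and the localized chain stabilizes, a contradiction.
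\end{proof}

\subsection{Raynaud's theta divisor}

For the rest of the paper, fix an ordinary curve $C$ of genus two over $k$ whose Jacobian $A$ contains an elliptic curve $T$. Then $T$ is ordinary too.

Such curves exist for all $p$. For odd $p$, let $f$ be a general cubic and take $y^2=f(x^2)$. Its Jacobian is isogenous to the product of the genus one curves $y^2=f(x)$ and $y^2=xf(x)$, which are ordinary. For $p=2$, take $y^2+y=x+1/x+1/(x+1)$. This curve is ordinary by the Deuring--Shafarevich formula. It has the non-hyperelliptic involution $(x,y)\mapsto(x+1,y+\zeta)$, where $\zeta^2+\zeta=1$, and the quotient has genus one.

Write $M_x$ for the degree zero line bundle corresponding to $x\in A(k)$, and $\theta$ for the principal polarization. The sheaf $B=F_*\cO_C/\cO_C$ is a vector bundle of rank $p-1$ with $\chi(B)=0$, and ordinarity means that $H^0(C,B)=0$. By Raynaud \cite[\S\S1.8 and 4.1]{Ray},
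\[
\Theta:=\{x\in A\mid H^0(C,B\otimes M_x^{-1})\ne0\}
\]
is the support of an effective divisor numerically equivalent to $(p-1)\theta$. The sequence $0\to M_x^{-1}\to F_*M_x^{-p}\to B\otimes M_x^{-1}\to0$ shows two things.
\begin{enumerate}[label=(\alph*)]
\item Every $x\ne0$ with $px=0$ lies on $\Theta$.
\item If $px\ne0$, then $H^1(C,M_x^{-1})$ and $H^1(C,M_x^{-p})$ are one-dimensional, and the Frobenius map between them is zero exactly when $x\in\Theta$.
\end{enumerate}

We need a point of $\Theta$ that is periodic under multiplication by $p$. The counting argument in the second paragraph of the next proof is of the kind used by Anderson--Indik \cite{AI} and Poonen \cite{Poo}.

\begin{lemma}\label{lem.point}
There is a point $a\in\Theta(k)$ of order prime to $p$ such that, for every $i\ge0$, the curve $p^ia+T$ does not contain $0$ and is not contained in $\Theta$.
\end{lemma}

\begin{proof}
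First, $\Theta$ has a component $D$ which is not a translate of an elliptic curve. Indeed, any elliptic curve $T'\subset A$ has $\theta\cdot T'\ge2$, because this number is the degree of $C\to A/T'$. If all components were translates of elliptic curves, there would therefore be at most $(p-1)\theta^2/2=p-1$ of them. Each would contain at most $p$ points killed by $p$. But by (a), $\Theta$ contains $p^2-1>p(p-1)$ such points.

Next we show that $D$ has infinitely many points of order prime to $p$. Let $\widetilde D$ be the normalization of $D$ and $A'$ its Jacobian. The induced homomorphism $h\colon A'\to A$ is surjective, by the choice of $D$. After translating an Abel--Jacobi embedding, we may thus assume that $\widetilde D\subset A'$ and $h(\widetilde D)=D$. Choose a finite field $\bF$ over which $\widetilde D\subset A'$ is defined, and $n$ such that $p^n$ kills the $p$-primary part of $A'(\bF)$. \'Etale isogenies onto $A'$ restrict to connected covers of $\widetilde D$ \cite[\S9]{Mil}, and $[p^n]$ is a purely inseparable isogeny followed by an \'etale one. So the curve $D'=[p^n]^{-1}(\widetilde D)_{\mathrm{red}}$ is geometrically irreducible.

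Let $\bF'/\bF$ be an extension of large prime degree $\ell$. Galois acts on the $p$-primary torsion of $A'(k)$ through $\mathrm{GL}_r(\bZ_p)$, where $r$ is the $p$-rank, and the finite quotients of this group have order prime to $\ell$. Hence $A'(\bF')$ and $A'(\bF)$ have the same $p$-primary part. For $y\in D'(\bF')$, the point $h(p^ny)\in D$ therefore has order prime to $p$. The map $D'\to D$ is finite, and $\#D'(\bF')\to\infty$ with $\ell$ by the Weil bounds. This gives infinitely many points.

Finally, let $\Lambda\subset A/T$ be the finite set consisting of $0$ and the points whose fibers lie in $\Theta$. Since $D\to A/T$ is finite, we can choose $a\in D$ of order prime to $p$ whose image $\bar a$ has larger order than every point of $\Lambda$. All $p^i\bar a$ have that same order, so none of them lies in $\Lambda$.
\end{proof}

\section{Frobenius trace ideals of a family of cones}

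Fix $a$ as in Lemma~\ref{lem.point}. Let $\pi\colon Y=C\times T\to T$ be the projection. Pulling back a Poincar\'e bundle normalized at a point of $C$ assigns a line bundle on $Y$ to every morphism $T\to A$, and this assignment is additive. Let $\cM$ be the line bundle belonging to $t\mapsto a+pt$, and set
\[
\cL=\omega_{Y/T}\otimes\cM,\qquad\cR=\bigoplus_{n\ge0}\pi_*\cL^n,\qquad X=\Spec_T\cR.
\]
We identify $T$ with the curve of vertices in $X$.

\begin{theorem}\label{thm.formula}
The variety $X$ is a normal, Cohen--Macaulay, $F$-injective quasi-projective threefold, smooth outside $T$, and $\cR_1$ is a line bundle on $T$. There are nonzero effective divisors $Z_0,Z_1,\dots$ on $T$ with
\[
\Supp Z_i=\{t\in T\mid p^i(a+pt)\in\Theta\}
\]
such that, for all $e\ge1$, the ideal $J_e\subset\cR$ is homogeneous and satisfies
\begin{equation}\label{eq.formula}
[J_e]_0=0,\qquad[J_e]_1=\cO_T(-Z_0-\dots-Z_{e-1})\cdot\cR_1.
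\end{equation}
\end{theorem}

\begin{proof}
We describe the singularities, compute Frobenius on $R^1\pi_*\cM^{-1}$, and then dualize.

\subsubsection*{Step 1: Singularities}
The complement $U=X\setminus T$ is the $\mathbb G_m$-bundle
\[
g\colon U=\Spec_Y\bigoplus_{n\in\bZ}\cL^n\longrightarrow Y,
\]
so it is smooth. For a closed point $t$, the bundle $L=\cL_t$ has degree two. It is not $\omega_C$, because $a+pt\ne0$. Thus $h^0(L)=1$, and $H^1(C,L^n)=0$ for $n\ge1$. By cohomology and base change, $X\to T$ is flat, and its fiber over $t$ is the spectrum of $G_t=\bigoplus_nH^0(C,L^n)$. This ring is normal of dimension two. Hence $X$ is normal and Cohen--Macaulay.

At the vertex we have $H^2_\fm(G_t)=\bigoplus_{n\le0}H^1(C,L^n)$. The kernel of Frobenius on the $n$-th summand is a quotient of $H^0(C,B\otimes L^n)$. As $L$ has a nonzero section, the latter space embeds in $H^0(C,B)=0$. So $G_t$ is $F$-injective. For Cohen--Macaulay rings, $F$-injectivity lifts from a Cartier divisor \cite{Fed}, and so $X$ is $F$-injective.

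\subsubsection*{Step 2: Frobenius on cohomology}
Let $\cN$ be a line bundle on $Y$ of fiber degree zero such that $\cN^p$ is nontrivial on every fiber. Frobenius gives a map of line bundles
\[
\gamma(\cN)\colon F^*R^1\pi_*\cN^{-1}\longrightarrow R^1\pi_*\cN^{-p}
\]
whose formation commutes with base change. By (b), it vanishes at $t$ exactly when $\cN_t\in\Theta$.

Let $\cN_i$ be the line bundle belonging to $t\mapsto p^ia+t$. By Lemma~\ref{lem.point}, the map $\gamma(\cN_i)$ is defined and not identically zero. Its divisor $D_i$ is nonzero because $\Theta$ supports an ample divisor. Now $\cM^{p^i}$ is the pullback of $\cN_i$ along $[p^{i+1}]\colon T\to T$. This map has ramification index $p^{i+1}$ at every point, as $T$ is ordinary. Therefore
\[
\operatorname{div}\gamma(\cM^{p^i})=[p^{i+1}]^*D_i=p^{i+1}Z_i
\]
for a nonzero effective divisor $Z_i$ with the stated support.

Put $\cH_i=R^1\pi_*\cM^{-p^i}$. The linearization $F^{e*}\cH_0\to\cH_e$ of the $e$-th Frobenius is the composite of the maps $(F^{e-1-i})^*\gamma(\cM^{p^i})$ for $0\le i<e$. It is therefore nonzero, with divisor
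\begin{equation}\label{eq.divisor}
\sum_{i=0}^{e-1}p^{e-1-i}\cdot p^{i+1}Z_i=q\,(Z_0+\dots+Z_{e-1}).
\end{equation}

\subsubsection*{Step 3: Duality}
The remaining assertions are local on $T$. So we replace $T$ by an affine open subset, shrink $X,Y,U$ accordingly, and write $\cR$ also for the coordinate ring of $X$.

\begin{claim}\label{clm.pieces}
The ideal $J_e$ is homogeneous, and $[J_e]_m$ is the image of evaluation at $1$,
\[
\Hom_Y(F^e_*\cO_Y,\cL^m)\longrightarrow H^0(Y,\cL^m).
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm.pieces}]
Since $X$ is normal and $T$ has codimension two, we have $\Hom_\cR(F^e_*\cR,\cR)=\Hom_U(F^e_*\cO_U,\cO_U)$. In $g_*F^e_*\cO_U=\bigoplus_nF^e_*\cL^n$, the terms with $q\mid n$ form a direct summand over $g_*\cO_U$ which contains $1$. By the projection formula, this summand corresponds to $g^*F^e_*\cO_Y$. Hence $J_e$ is the image of evaluation on
\[
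\Hom_U(g^*F^e_*\cO_Y,\cO_U)=\bigoplus_m\Hom_Y(F^e_*\cO_Y,\cL^m).\qedhere
\]
\end{proof}

For $m=0$ the source in Claim~\ref{clm.pieces} is $H^0(Y,\omega_Y^{1-q})$. It vanishes because $\omega_Y^{1-q}$ has negative fiber degree.

For $m=1$ we use relative duality \cite{Kle}. For coherent $\mathcal G$ on $Y$, it gives a natural isomorphism
\[
\Hom_Y(\mathcal G,\omega_{Y/T}\otimes\cM)\cong\Hom_T\big(R^1\pi_*(\mathcal G\otimes\cM^{-1}),\cO_T\big).
\]
Apply this to $\cO_Y\to F^e_*\cO_Y$. We find that $\cR_1=\cH_0^\vee$, and that evaluation is the $\cO_T$-dual of the Frobenius map $\cH_0\to F^e_*\cH_e$.

After shrinking $T$, let $f$ be an equation for $Z_0+\dots+Z_{e-1}$. By \eqref{eq.divisor} there are generators $\eta_0$ of $\cH_0$ and $\eta_e$ of $\cH_e$ for which the Frobenius map is
\[
\eta_0\longmapsto F^e_*(f^q\eta_e)=f\cdot F^e_*\eta_e.
\]
Since $T$ is smooth and affine, $F^e_*\eta_e$ spans a free direct summand of $F^e_*\cH_e$. So the dual map has image $f\cdot\cH_0^\vee$, which proves \eqref{eq.formula}.
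\end{proof}

\section{Proof of main results}

We begin with the consequences of Theorem~\ref{thm.formula}, and keep its notation until the end of the proof of Theorem~\ref{thm.plus}.

\begin{theorem}\label{thm.fail}
On $X$ we have $J_e\ne J_{e+1}$ for all $e\ge0$. If $x\in T(k)$ is one of the infinitely many points of $p$-power order, then the chain $J_e(\cO_{X,x})$ does not stabilize.
\end{theorem}

\begin{proof}
The first assertion follows from \eqref{eq.formula}, since $J_0=\cO_X$ and every $Z_e$ is nonzero. There are infinitely many points of $p$-power order because $T$ is ordinary. Let $x$ be one of them. Then $p^{i+1}x=0$ for large $i$, and $p^ia=a$ for infinitely many $i$. As $a\in\Theta$, the point $x$ lies on infinitely many $Z_i$. So the multiplicity $n_e$ of $Z_0+\dots+Z_{e-1}$ at $x$ tends to infinity.

Put $R=\cO_{X,x}$ and $\fq=\cR_{\ge2}\cdot R$. Let $u$ be a uniformizer of $\cO_{T,x}$ and $s$ a generator of $\cR_1$ at $x$. Then $R/\fq=\cO_{T,x}\oplus\cO_{T,x}\,s$, and \eqref{eq.formula} says that
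\begin{equation}\label{eq.local}
u^{n_e}s\in J_e(R)\subseteq(u^{n_e}s)+\fq\qquad\text{for all }e\ge1.
\end{equation}
Hence not even the images of the $J_e(R)$ in $R/\fq$ stabilize.
\end{proof}

In the next two theorems, $x,R,\fq,u$ and $s$ are as in this proof.

\begin{theorem}\label{thm.loc}
We have $J_\infty(R)\cdot R[1/u]\ne J_\infty(R[1/u])$. Moreover, there is a six-dimensional normal Cohen--Macaulay local domain $Q$, essentially of finite type over $k$, with $J_\infty(Q)\cdot\widehat Q\ne J_\infty(\widehat Q)$.
\end{theorem}

\begin{proof}
By \eqref{eq.local} we have $J_\infty(R)\subseteq\fq$ and $s\in J_\infty(R[1/u])$. Since $s\notin\fq R[1/u]$, the first assertion follows.

For the second, we first find a point $y\in T(k)$ that lies on no $Z_i$. There are only finitely many curves $p^ia+T$, so their union meets $\Theta$ in a finite set. Choose a prime $\ell\ne p$ which divides the order of no point of this set, and in particular not that of $a$. If $y$ has order $\ell$, then the order of each $p^i(a+py)$ is divisible by $\ell$, so $y$ is as required. By \eqref{eq.formula}, a generator $s'$ of $\cR_1$ at $y$ belongs to $J_\infty(\cO_{X,y})$. Fix also a nonzero $c\in J_\infty(R)$. One exists by Proposition~\ref{prop.rho}(1)--(3) below, which is independent of this theorem.

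Exchanging the factors acts freely on the complement of the diagonal in $X\times X$. Let $Q$ be the local ring of the quotient at the image of $(y,x)$, and let $Q'=\cO_{X\times X,(y,x)}$. The extension $Q\to Q'$ is essentially \'etale, and both rings have the same completion. In particular $Q$ is normal and Cohen--Macaulay. Since $k$ is perfect, $F^e_*\cO_{X\times X}=F^e_*\cO_X\boxtimes F^e_*\cO_X$. The Frobenius trace ideals of $X\times X$ are therefore $J_e\boxtimes J_e$, and so $s'\otimes c\in J_\infty(\widehat Q)$.

Let $\fq_1$ and $\fq_2$ be the pullbacks of the ideal $\cR_{\ge2}$ along the two projections. They are primary to $T\times X$ and $X\times T$, respectively. Let $f\in J_\infty(Q)$. By \eqref{eq.local} and Krull's intersection theorem, $f\in\fq_2Q'$. So $f$ lies in $\fq_2$ at the generic point of $X\times T$. Being a symmetric rational function, it also lies in $\fq_1$ at the generic point of $T\times X$. As $\fq_1$ is primary, we get $f\in\fq_1Q'$. Thus $J_\infty(Q)\widehat Q\subseteq\fq_1\widehat Q$, and this ideal does not contain $s'\otimes c$.
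\end{proof}

The next proof uses Brenner's description of plus closure in terms of multisections of torsors \cite{Bre}.

\begin{theorem}\label{thm.plus}
We have $\tr(S)\ne\tau_+(R)$ for every module-finite extension domain $S$ of $R$. If $P\subset R$ is the prime ideal of $T$, then $\tau_+(R)_P\ne\tau_+(R_P)$.
\end{theorem}

\begin{proof}
We have $\tau_+(R)\subseteq J_\infty(R)\subseteq\fq$. The trace ideals of the finite extension domains of $R_P$ form a downward directed family. All of them contain the big test ideal of $R_P$ \cite[\S3]{DT}, which has finite colength because $R_P$ is an isolated singularity. So $\tau_+(R_P)$ is a member of this family. Both assertions therefore follow from the next claim.

\begin{claim}\label{clm.cover}
If $S$ is a module-finite extension domain of $R_P$, then $\tr(S)\not\subseteq\fq R_P$.
\end{claim}

To prove it, let $K=k(T)$, and let $M$ and $L$ be the restrictions of $\cM$ and $\cL$ to $C_K$. The bundle $M$ is not torsion, since $t\mapsto a+pt$ is not constant. The ring $R_P$ is the local ring at the vertex of $G=\bigoplus_nH^0(C_K,L^n)$. Let $g\colon U'\to C_K$ be the projection from the punctured spectrum of $R_P$. Then $g^*L$ is trivial, and the canonical module restricts to $g^*\omega_{C_K}\cong g^*M^{-1}$ on $U'$. By local duality, the injective hull of the residue field is
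\[
E=H^1(U',g^*\omega_{C_K})=\bigoplus_{n\le0}H^1(C_K,\omega_{C_K}\otimes L^n).
\]
Choose $\eta\ne0$ in the piece $H^1(C_K,M^{-1})$ of degree $-1$, and let
\[
0\to M^{-1}\to\cV\to\cO_{C_K}\to0
\]
be the corresponding extension. Locally on $C_K$, let $v_0\in\cV$ lift $1$ and let $v_1$ generate $M^{-1}$.

Suppose that $\tr(S)\subseteq\fq R_P$. For degree reasons $\fq$ kills $\eta$, so $\eta$ dies in $E\otimes S$ by \eqref{eq.matlis}. Hence the pullback of $\cV$ to the preimage of $U'$ in $\Spec S$ has a section lifting $1$. Locally this section is a linear form $v_0+fv_1$. Take its norm for the extension $\Frac S/\Frac R$, of degree $d$ say. Since $U'$ is normal, the result is a section of $g^*\Sym^d\cV$ mapping to $1\in R_P$. Thus the homogeneous map
\[
\bigoplus_nH^0(C_K,\Sym^d\cV\otimes L^n)\longrightarrow G
\]
is surjective at the vertex. It follows that some $w\in H^0(C_K,\Sym^d\cV)$ maps to $1$.

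Locally, $w$ is a binary form which is monic in $v_0$. On the normalization $C'$ of $C_K$ in a splitting field, we can write $w=\prod_j(v_0+f_jv_1)$. The $f_j$ are integral, so the factors are global sections of $\cV|_{C'}$ lifting $1$. Their differences are sections of $M^{-1}|_{C'}$. This bundle has degree zero, and it is nontrivial because its norm is a nonzero power of $M$. So all the factors coincide, and $w=(v_0+f_1v_1)^d$.

Write $d=qd'$ with $q=p^e$ and $p\nmid d'$. The coefficient of $v_0^{d-q}v_1^q$ in $w$ is $d'f_1^q$, so $f_1^q\in\cO_{C_K}$. Then $v_0^q+f_1^qv_1^q$ is a global section of $F^{e*}\cV\subseteq\Sym^q\cV$ lifting $1$, which means that $F^e(\eta)=0$. But by Step~2 in the proof of Theorem~\ref{thm.formula}, $F^e$ is injective on $H^1(C_K,M^{-1})$. This contradiction proves the claim and the theorem.
\end{proof}

We turn to Theorem~B. From now on $R$ and $X$ are an arbitrary $F$-finite Noetherian ring and scheme.

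\begin{definition}
A finite $R$-module $N$ is \emph{recurrent} if $F_*N$ generates $N$. Let $\rho(R)$ be the sum of the ideals $\tr(N)$ over all recurrent $N$.
\end{definition}

Recurrent modules are a special case of Blickle's $F$-pure Cartier modules \cite{Bli}. What matters below is that we allow all of them, and not only ideals of $R$.

\begin{proposition}\label{prop.rho}
The ideal $\rho(R)$ has the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\rho(R)\subseteq J_e(R)$ for all $e$.
\item The formation of $\rho(R)$ commutes with localization.
\item $\rho(R)=R$ if and only if $R$ is $F$-pure.
\item If $R$ is normal and local with finitely generated anticanonical algebra, then $J_e(R)=\rho(R)$ for $e\gg0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $N$ be recurrent. Since $F_*$ is exact, $F^e_*R$ generates $F^e_*N$, which in turn generates $N$. So $\tr(N)\subseteq J_e(R)$.

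(2) Localizations of recurrent modules are recurrent. Conversely, let $N'$ be recurrent over a localization of $R$. Choose a finite $R$-module $N$ localizing to $N'$. Clearing denominators gives maps $\psi_1,\dots,\psi_r\colon F_*N\to N$ which are jointly surjective after localization. The stable member of the chain in Lemma~\ref{lem.gabber} is then recurrent, and it localizes to $N'$.

(3) If $R$ is $F$-pure, then the module $R$ is recurrent. The converse follows from (1).

(4) Let $K$ be a canonical divisor. The Frobenius trace of $R(K)$ extends to a $p^{-1}$-linear map $\Phi$ of $\Frac R$, and $\Phi(R(K+pD))\subseteq R(K+D)$ for every Weil divisor $D$. Duality for Frobenius gives $J_e(R)=\Phi^e(R(K-qK))$, as in \cite[\S2.1]{GS}.

By assumption, $\Gamma=\bigoplus_{m\ge0}R(-mK)z^m$ is an $F$-finite Noetherian ring. On the free $\Gamma$-module
\[
W=z\Gamma=\bigoplus_{m\ge1}R(K-mK)z^m,
\]
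define $\kappa(wz^m)=\Phi(w)z^{m/p}$ if $p\mid m$, and $\kappa(wz^m)=0$ otherwise. This is a $\Gamma$-linear map $F_*W\to W$. By Lemma~\ref{lem.gabber}, the graded submodule $V=\kappa^e(W)$ is independent of $e$ for $e\gg0$. Thus $V_1=J_e(R)z$ for $e\gg0$, and $\kappa\colon F_*V_{pm}\to V_m$ is surjective for every $m$.

Choose $n\ge1$ such that $V$ is generated over $\Gamma$ in degrees at most $n$, and put $N=V_1\oplus\dots\oplus V_n$. Multiplying by homogeneous elements of $\Gamma$ shows that the $R$-module $N$ generates every graded piece of $V$. Hence $F_*N$ generates each $F_*V_{pm}$, and with it each $V_m$. So $N$ is recurrent. For $e\gg0$ its summand $V_1$ is isomorphic to $J_e(R)$, whence $J_e(R)\subseteq\tr(N)\subseteq\rho(R)$.
\end{proof}

By Proposition~\ref{prop.rho}(1)--(3), the ideals $\rho(R)$ glue to a coherent ideal $\rho_X$ which lies in every $J_e$ and cuts out the non-$F$-pure locus.

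\begin{theorem}\label{thm.stab}
Assume that the local ring of each non-closed point of $X$ is either $F$-pure, or normal with finitely generated anticanonical algebra. Then for $e\gg0$ the sheaf $J_e/\rho_X$ has finite length and $J_e=J_{e+1}$.
\end{theorem}

\begin{proof}
The supports of the coherent sheaves $J_e/\rho_X$ descend, so for $e\gg0$ they all equal one closed set. By Proposition~\ref{prop.rho}, this set contains no non-closed point. It is therefore a finite set of closed points. Hence $J_e/\rho_X$ has finite length for $e\gg0$, and the chain stabilizes.
\end{proof}

\begin{thebibliography}{CEMS18}

\bibitem[Aji26]{Aji} R.~Ajit, \emph{$F$-jumping numbers can be irrational}, arXiv:2605.26354.

\bibitem[AI85]{AI} G.~W.~Anderson and R.~Indik, \emph{On primes of degree one in function fields}, Proc. Amer. Math. Soc. \textbf{94} (1985).

\bibitem[Bli13]{Bli} M.~Blickle, \emph{Test ideals via algebras of $p^{-e}$-linear maps}, J. Algebraic Geom. \textbf{22} (2013).

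\bibitem[BB11]{BB} M.~Blickle and G.~B\"ockle, \emph{Cartier modules: finiteness results}, J. Reine Angew. Math. \textbf{661} (2011).

\bibitem[BST15]{BST} M.~Blickle, K.~Schwede and K.~Tucker, \emph{$F$-singularities via alterations}, Amer. J. Math. \textbf{137} (2015).

\bibitem[Bre03]{Bre} H.~Brenner, \emph{Tight closure and projective bundles}, J. Algebra \textbf{265} (2003).

\bibitem[BM10]{BM} H.~Brenner and P.~Monsky, \emph{Tight closure does not commute with localization}, Ann. of Math. (2) \textbf{171} (2010).

\bibitem[CEMS18]{CEMS} A.~Chiecchio, F.~Enescu, L.~E.~Miller and K.~Schwede, \emph{Test ideals in rings with finitely generated anti-canonical algebras}, J. Inst. Math. Jussieu \textbf{17} (2018).

\bibitem[DT21]{DT} R.~Datta and K.~Tucker, \emph{Openness of splinter loci in prime characteristic}, arXiv:2103.10525.

\bibitem[Fed83]{Fed} R.~Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer. Math. Soc. \textbf{278} (1983).

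\bibitem[Gab04]{Gab} O.~Gabber, \emph{Notes on some $t$-structures}, in: Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem[GS18]{GS} P.~Graf and K.~Schwede, \emph{Discreteness of $F$-jumping numbers at isolated non-$\bQ$-Gorenstein points}, Proc. Amer. Math. Soc. \textbf{146} (2018); arXiv:1605.03825.

\bibitem[HU26]{HU} C.~Hacon and S.~Urbinati, \emph{Weil divisors and accumulating jumping numbers}, arXiv:2612.15378.

\bibitem[HS77]{HS} R.~Hartshorne and R.~Speiser, \emph{Local cohomological dimension in characteristic $p$}, Ann. of Math. (2) \textbf{105} (1977).

\bibitem[Kle80]{Kle} S.~L.~Kleiman, \emph{Relative duality for quasi-coherent sheaves}, Compositio Math. \textbf{41} (1980).

\bibitem[Lyu97]{Lyu} G.~Lyubeznik, \emph{$F$-modules: applications to local cohomology and $D$-modules in characteristic $p>0$}, J. Reine Angew. Math. \textbf{491} (1997).

\bibitem[Mil86]{Mil} J.~S.~Milne, \emph{Jacobian varieties}, in: Arithmetic geometry, Springer, 1986.

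\bibitem[Poo05]{Poo} B.~Poonen, \emph{Multiples of subvarieties in algebraic groups over finite fields}, Int. Math. Res. Not. (2005).

\bibitem[Ray82]{Ray} M.~Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France \textbf{110} (1982).

\end{thebibliography}

\end{document}
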